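# Integral models from specialization maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal O$ be a complete discrete valuation ring with perfect residue field of characteristic $p>0$. We determine when a normal projective variety over the fraction field can be glued to a perfect projective scheme along a specialization map, producing a proper algebraic space over $\mathcal O$. This is possible if and only if specialization preserves the dimension of every subvariety. Similarly, contractions of the two fibers of a normal projective family glue if and only if they agree on dimensions. The input includes neither a formal scheme nor a line bundle on the total space. The proof rests on a non-archimedean Demailly–Păun theorem for projective varieties, which we establish in every residue characteristic.

## 1. Introduction

Let $\mathcal O$ be a complete discrete valuation ring with fraction field $K$ and residue field $k$. Achinger and Youcis [AY] showed that a model of a $K$-variety $U$ amounts to a formal model of an open part of $U^{\rm an}$. Their description still involves all thickenings of the special fiber. We ask whether these can be dropped:

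*Given $U$, a $k$-scheme $Y$, and a rule specializing points of $U$ to points of $Y$, when do they come from a model?*

**Example 1.1 (Curves and surfaces).** On a normal projective model $X$ of a curve, any proper subset of the components of $X_k$ can be contracted [BLR, §6.7]. One lifts to $X$ a divisor meeting exactly the other components. In higher dimension $H^2(X_k,\mathcal O_{X_k})$ obstructs this argument, and a contraction may not exist. If an abelian surface reduces to a product $E_1\times E_2$, no model has special fiber $E_1$, since a surface cannot specialize to a curve.

In residue characteristic $p$, such a drop in dimension turns out to be the only obstruction.

**Theorem 1.2** (see Theorem 2.2). *Let $k$ be perfect of characteristic $p$, and let $U$ be a normal projective $K$-variety. The normal proper models of $U$ with projective special fiber correspond bijectively to the connected specialization maps $\mathrm{sp}\colon U\rightsquigarrow Y$, with $Y$ perfect and projective, such that*
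$$\dim \mathrm{sp}(Z)=\dim Z\quad\text{for every closed subvariety } Z\subseteq U .$$

Here models are algebraic spaces, and need not be schemes. The same condition governs morphisms out of a model.

**Theorem 1.3** (see Theorems 2.4 and 3.4). *Let $k$ have characteristic $p$, and let $X$ be a normal integral projective flat $\mathcal O$-scheme. Let $u\colon X_K\to U$ and $f\colon X_k\to Y$ be morphisms to projective schemes, with $u_*\mathcal O_{X_K}=\mathcal O_U$. Then $u$ extends to a morphism onto a proper model of $U$ contracting the same curves of $X_k$ as $f$ if and only if $\dim u(Z_K)=\dim f(Z_k)$ for every horizontal subvariety $Z\subseteq X$.*

Both results come from a positivity criterion for line bundles that exist only on the special fiber.

**Theorem 1.4** (see Theorem 2.6). *Let $k$ be arbitrary, let $X$ be projective and flat over $\mathcal O$, and let $A$ be a nef line bundle on $X_k$. Then $A$ becomes ample after adding a vertical $\mathbb Q$-divisor on an admissible blowup if and only if $(A^{\dim Z_K}\cdot Z_k)>0$ for every horizontal subvariety $Z\subseteq X$.*

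### Relationship to earlier results

Lourenço proved that a normal formal model is determined by its generic fiber, its perfect special fiber and the specialization map ([Lo], [SW, Theorem 18.4.2]). This principle is central to the theory of local models [AGLR]. It is the uniqueness half of Theorem 1.2; our contribution is existence.

The theorems of Artin [Ar] and of [AY] produce a model from a formal one, and we use them in the last step. Following Keel [Ke] and Cascini–Tanaka [CT], Witaszek [Wi] proved that a line bundle on $X$ is semiample if it is semiample on both fibers. This yields Theorem 1.3 when $u$ and $f$ are defined by a single line bundle on $X$. Theorem 1.3 requires no such line bundle, and its conclusion is accordingly an algebraic space.

If $A$ lifts to $X$, Theorem 1.4 reduces to the Nakai–Moishezon criterion on $X_K$. In general $A$ plays the role of a transcendental class, as in the non-archimedean Kähler structures of Kontsevich and Tschinkel (see [Yu]). Theorem 2.6 is thus the analogue of the Demailly–Păun theorem [DP] for projective varieties.

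### Idea of proof and the hypotheses

The main step is a Morse inequality for $A$ (Theorem 2.7).

(a) We construct vertical divisors $\varphi_n$ with $A+\varphi_n$ nef, which imitate a pole along a fixed hypersurface to order $\pi^n$ and stay bounded on some component of $X_k$. This adapts Witt Nyström's envelope argument [WN]. Its analytic input is replaced by a count of sections in the style of Yuan [Yua] (cf. [BFJ], [BGJKM]). The count applies because $A$ is algebraic on the supports of certain cutoff divisors.

(b) We let $n\to\infty$ using test ideals, constructed as in [BMP+], [TY] and [HLS] from Bhatt's vanishing theorem [Bh]. Multiplier and test ideals were used to regularize envelopes in algebraic classes in [BFJ] and [FGK].

Induction on subvarieties, as in [DP], then gives Theorem 1.4. The passage to contractions uses the $p$-th power argument of Artin and Keel, and it fails in residue characteristic zero (Example 3.2). Projectivity of $U$ and $Y$ is needed in (a). We do not treat non-proper models or non-algebraic rigid spaces.

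### Outline of the article

In §2 we give definitions and precise statements. In §3 we discuss examples and deduce Theorem 1.3. In §4 we collect tools on divisors and test ideals, and in §5 we prove the theorems of §2.

### Notation and conventions

- We fix a uniformizer $\pi$ of $\mathcal O$. Varieties are integral.
- A *model* is a proper flat algebraic space over $\mathcal O$.
- A *horizontal subvariety* $Z$ of a model is an integral closed subspace flat over $\mathcal O$. Thus $\dim Z_k=\dim Z_K$.
- An ideal is *open* if it contains a power of $\pi$.
- Line bundles are written additively.

## 2. Specialization triples

### 2.1. Specialization maps

In this subsection $k$ is perfect of characteristic $p$. Let $U$ be a normal projective $K$-variety, and let $Y$ be the perfection of a projective $k$-scheme.

**Definition 2.1.** A *specialization map* $\mathrm{sp}\colon U\rightsquigarrow Y$ is a $k$-morphism $f\colon X_k^{\rm perf}\to Y$, where $X$ is a normal projective model of $U$. Two such morphisms are identified if they agree on a model dominating both. For a closed subvariety $Z\subseteq U$ with closure $\overline Z\subseteq X$, we put $\mathrm{sp}(Z)=f(\overline Z_k)$. We call $\mathrm{sp}$ *connected* if $f$ is surjective with geometrically connected fibers, and we then call $(U,Y,\mathrm{sp})$ a *specialization triple*.

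These notions do not depend on $X$, by Zariski's connectedness theorem. The adic space $U^{\rm an}$ has underlying space $\varprojlim_X|X_k|$, so $\mathrm{sp}$ induces a continuous map $|U^{\rm an}|\to|Y|$. A morphism of triples is a pair of morphisms $U\to U'$ and $Y\to Y'$ commuting with suitable representatives of the specialization maps.

Let $\mathbf{Mod}$ be the category of normal integral models whose two fibers are projective schemes. By [RG, 5.7.12], every $X$ in $\mathbf{Mod}$ is dominated by a normal projective model of $X_K$. It therefore has an associated triple $\mathfrak s(X)=(X_K,X_k^{\rm perf},\mathrm{sp})$.

**Theorem 2.2.** *The functor $\mathfrak s$ is fully faithful. A triple $(U,Y,\mathrm{sp})$ lies in its essential image if and only if $\dim\mathrm{sp}(Z)=\dim Z$ for every closed subvariety $Z\subseteq U$.*

### 2.2. Lifting contractions

Let $k$ have characteristic $p$. Let $X$ be a projective model, not necessarily normal, and let $f\colon X_k\to Y$ be a morphism to a projective $k$-scheme.

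**Definition 2.3.** A *lift* of $f$ is a morphism of models $g\colon X\to X'$ such that:

- $g_K$ is an isomorphism and $g_*\mathcal O_X=\mathcal O_{X'}$;
- for some power $q$ of $p$, the composite of $f$ with the relative Frobenius $Y\to Y^{(q)}$ equals $g_k$ followed by a finite morphism.

**Theorem 2.4.** *The morphism $f$ has a lift if and only if $\dim f(Z_k)=\dim Z_K$ for every horizontal subvariety $Z\subseteq X$.*

### 2.3. Kähler classes

Now let $k$ be arbitrary, and let $X$ be a projective model with an ample line bundle $L$.

**Definition 2.5.** An element $A\in\mathrm{Pic}(X_k)_{\mathbb Q}$ is *Kähler* if there are an open ideal $\mathfrak b$ and a rational $\lambda>0$ such that $A-\lambda E_{\mathfrak b}$ is ample on the special fiber of the blowup of $\mathfrak b$. Here $E_{\mathfrak b}$ is the exceptional divisor.

**Theorem 2.6.** *The class $A$ is Kähler if and only if*
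$$\big((A+tL)^{\dim Z_K}\cdot Z_k\big)>0$$
*for all horizontal subvarieties $Z\subseteq X$ and all real $t\geqslant0$. If $A$ is nef, it suffices to take $t=0$.*

The proof depends on the following Morse inequality. We write $\deg$ for intersection numbers on the special fiber.

**Theorem 2.7.** *Let $X$ be normal and integral of relative dimension $d\geqslant1$. Let $A\in\mathrm{Pic}(X_k)_{\mathbb Q}$ be nef, and let $N$ be a nef $\mathbb Q$-Cartier divisor on $X$ with*
$$\deg(A+N)^d<2\deg A^d.$$
*Then there are a projective birational morphism $X'\to X$, with $X'$ normal, and an effective $\mathbb Q$-Cartier divisor $E$ on $X'$ such that $A-N-E$ is ample on $X'_k$.*

## 3. Examples and further results

### 3.1. The hypotheses are needed

In Theorem 2.4 it is not enough to test curves, even when $f$ is birational.

**Example 3.1.** Let $S$ be a projective abelian scheme with geometrically simple generic fiber and with $S_k=E_1\times E_2$ a product of elliptic curves. Let $X=\mathbb P(\mathcal O_S\oplus L)$ with $L$ very ample. Let $c$ be the morphism contracting the negative section $\sigma\simeq S$ to the vertex of a cone, and put $f=(c_k,\mathrm{pr}_{E_1})$.

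Then $f$ is birational onto its image. Every curve on $S_K$ is ample, so $f$ contracts the special fiber of no horizontal curve. But $f(\sigma_k)$ is a curve, so $f$ has no lift.

The theorem also needs positive residue characteristic.

**Example 3.2.** Let $\mathcal O=\mathbb C[[\pi]]$, and let $x$ be a point on a smooth projective complex curve $C$ of genus at least $2$. Choose $\eta\in H^1(C,\mathcal O_C)$ with nonzero image in $H^1(C,\mathcal O_C(x))$. Compactify the $\mathbb G_a$-torsor on $C_{\mathcal O}$ of class $\pi\eta$ to a $\mathbb P^1$-bundle, and let $X$ be its blowup along the curve $\{x\}\times\mathbb P^1$ in the special fiber.

Then $X_k=T\cup P$, where $T=C\times\mathbb P^1$ and $P$ is exceptional. Let $f\colon X_k\to P$ be the retraction collapsing the curves $C\times\{t\}$. The divisor $T$ has degree $-1$ on these curves and degree $0$ on the special fiber of any horizontal curve. So the dimension condition holds.

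Suppose that a morphism from $X$ to an algebraic space contracted exactly these curves. Then a nonconstant function $v$ on some étale open $V$ of $\mathbb A^1$ would extend to the first-order neighborhood of $C\times V$. The obstruction is $v'\eta\in H^1(C,\mathcal O_C(x))\otimes\mathcal O(V)$, which is nonzero.

### 3.2. Homogeneous generic fibers

For abelian varieties and flag varieties there is only one condition to check.

**Proposition 3.3.** *In Theorem 2.4, suppose that $X$ is normal and integral and that $X_K$ is homogeneous under a smooth connected $K$-group $G$. Then $f$ has a lift if and only if $\dim f(X_k)=\dim X_K$.*

*Proof.* Assume the equality, with $\dim X_K\geqslant1$, and put $A=f^*\mathcal O_Y(1)$. Theorem 2.7 with $N=0$ gives $X'$ and $E$ with $A-E$ ample. Let $\Sigma\subsetneq X_K$ be a closed set containing the image of $E_K$, outside of which $X'_K\to X_K$ is an isomorphism.

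Let $Z$ be horizontal with $Z_K\not\subseteq\Sigma$ of dimension $e$, and let $Z'$ be its strict transform. The class $E\cdot[Z'_k]=\mathrm{div}(\pi)\cdot[E|_{Z'}]$ is effective. Hence $(A^e\cdot Z_k)\geqslant((A-E)^e\cdot Z'_k)>0$, which means that $\dim f(Z_k)=e$.

Since $X_K$ is proper, all $\gamma\in G(K)$ close enough to $1$ act trivially on specializations of points. Such $\gamma$ are Zariski dense in $G$. So any subvariety can be moved out of $\Sigma$ without changing its specialization. ∎

### 3.3. Gluing contractions of both fibers

**Theorem 3.4.** *With $X$, $u$ and $f$ as in Theorem 1.3, the following are equivalent.*

*(a) The map $u$ extends to a morphism $g\colon X\to X'$ onto a model of $U$, such that $g$ and $f$ contract the same curves of $X_k$.*

*(b) For every horizontal subvariety $Z\subseteq X$, one has $\dim u(Z_K)=\dim f(Z_k)$.*

*Proof.* If (a) holds, then $\dim f(Z_k)=\dim g(Z)_k=\dim u(Z_K)$. Now assume (b).

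**Step 1.** Let $R\subseteq X\times X$ be the closure of $X_K\times_UX_K$. A geometric fiber of $u$ is connected, so its specialization is connected. By (b), the image of this specialization under $f$ is finite, hence a point. Closed points of $R_k$ lift to $R_K$, so $R_k\subseteq X_k\times_YX_k$ as sets.

**Step 2.** For a normal projective model $P$ of $U$, let $X_P\subseteq X\times P$ be the closure of the graph of $u$. Let $\Sigma_P\subseteq X_k\times X_k$ be the image of $(X_P\times_PX_P)_k$. These closed sets shrink as $P$ is refined, so they stabilize to a set $\Sigma$. We claim that $\Sigma\subseteq R_k$.

By quasi-compactness, a point $z\in\Sigma$ lifts to compatible points $z_P\in X_P\times_PX_P$. Let $\mathcal A$, $\mathcal B$ and $\mathcal B'$ be the colimits of the local rings at their images in $P$ and in the two copies of $X_P$. Put $J=\bigcap_n\pi^n\mathcal A$, so that $\pi J=J$. Every finitely generated open ideal of $\mathcal A$ is principal. Hence $\mathcal A/J$ is a valuation ring in which each nonzero element divides a power of $\pi$.

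The rings $\mathcal B/J\mathcal B$ and $\mathcal B'/J\mathcal B'$ have no $\pi$-torsion, so they are flat over $\mathcal A/J$. Their tensor product over $\mathcal A/J$ is therefore flat over $\mathcal O$. Its spectrum maps to $X\times X$ with generic fiber landing in $R$, so it maps into $R$. The image contains $z$, proving the claim.

**Step 3.** Choose $P$ with $\Sigma_P=\Sigma$. By Steps 1 and 2, the image of $(X_P)_k$ in $P_k\times Y$ is finite and universally homeomorphic over $P_k$. A power of its Frobenius thus factors through $P_k$. This gives $f'\colon P_k\to Y^{(q)}$, compatible with $f$ on points.

Every horizontal subvariety of $P$ is the image of one in $X_P$. By (b) and Theorem 2.4, $f'$ has a lift $P\to X'$. The composite $X_P\to X'$ contracts exactly the curves of $(X_P)_k$ that are contracted in $Y$. So its graph has image in $X\times X'$ finite and birational over $X$. As $X$ is normal, this image is the graph of the required $g$. ∎

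## 4. Divisors and test ideals

In this section $X$ is a normal integral projective model of relative dimension $d\geqslant1$, and $k$ is arbitrary.

### 4.1. Divisors on modifications

A *modification* is a projective birational morphism $X'\to X$ with $X'$ normal. It is *admissible* if it is the normalized blowup of an open ideal. Admissible modifications are cofiltered and closed under composition.

A *divisor* is a $\mathbb Q$-Cartier $\mathbb Q$-divisor on a modification, and a *class* is an element of some $\mathrm{Pic}(X'_k)_{\mathbb Q}$. We identify both with their pullbacks. Divisors define classes. A class is *nef* if it has nonnegative degree on all curves in $X'_k$.

A divisor is *vertical* if it is supported on the special fiber. We regard $c\in\mathbb Q$ as the vertical divisor $c\,\mathrm{div}(\pi)$, whose class is zero. For a generic point $\xi$ of $X_k$, put $D(\xi)=\mathrm{ord}_\xi D/\mathrm{ord}_\xi\pi$.

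A nonzero ideal $\mathfrak a$ defines an effective divisor $[\mathfrak a]$ on its normalized blowup, and $[\mathfrak a+\mathfrak b]=\min([\mathfrak a],[\mathfrak b])$. Blowing up a sum of two invertible fractional ideals shows that any two divisors have a minimum and a maximum, computed valuation by valuation. Moreover, $D_1-\min(D_1,D_2)$ and $D_2-\min(D_1,D_2)$ have disjoint supports.

For vertical $D$, let $D\cdot\alpha_1\cdots\alpha_d$ be the degree of the product of classes $\alpha_1\cdots\alpha_d$ on the cycle of $D$. This is independent of the modification, and it is nonnegative if $D\geqslant0$ and the $\alpha_i$ are nef. If $\alpha_1$ is the class of a vertical divisor, that divisor may be interchanged with $D$. In particular, $\deg(\alpha_1\cdots\alpha_d)=1\cdot\alpha_1\cdots\alpha_d$ is unchanged when vertical divisors are added to the $\alpha_i$.

**Lemma 4.1.** *Let $\alpha$ be a class.*

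*(a) If $\alpha+D_1$ and $\alpha+D_2$ are nef, then so is $\alpha+\max(D_1,D_2)$.*

*(b) If $D$ is vertical and $\alpha_2,\dots,\alpha_d$ are nef, then $D\cdot D\cdot\alpha_2\cdots\alpha_d\leqslant0$.*

*(c) If $E\geqslant0$ and $\alpha-\min(E,n)$ is nef for all large $n$, then $\alpha-E$ is nef.*

*Proof.* (a) The divisors $\max(D_1,D_2)-D_i$ are effective with disjoint supports. So any curve has nonnegative degree against one of them.

(b) Pull back to a regular alteration [dJ, Theorem 6.5]. Write $\mathrm{div}(\pi)=\sum m_iE_i$ and $D=\sum a_im_iE_i$. The number in question becomes
$$-\sum_{i<j}(a_i-a_j)^2m_im_j\,E_i\cdot E_j\cdot\alpha_2\cdots\alpha_d\leqslant0.$$

(c) Let $C$ be a curve in the special fiber of a modification carrying $E$. Choose a discrete valuation $v$ centered at its generic point, and take $n>v(E)/v(\pi)$. On a modification carrying $\min(E,n)$, the center of $v$ lies in the support of $n-\min(E,n)$. Its closure contains a curve $C'$ dominating $C$, and $E=\min(E,n)$ near $C'$. Hence $(\alpha-E)\cdot C'\geqslant0$. ∎

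### 4.2. Counting sections

**Lemma 4.2.** *Let $M$ be an ample and $N_1,N_2$ be nef $\mathbb Q$-Cartier divisors on $X$, with $G=N_1-N_2$ vertical and effective. For every rational $t\in(0,1]$ there is a divisor $D$ on an admissible modification such that $0\leqslant D\leqslant tG$, the class $M+D$ is nef, and*
$$D\cdot M^d\geqslant t\,G\cdot M^d-dt^2\,G\cdot(2M+N_1+N_2)^d.$$

*Proof.* Assume $G\ne0$. Replace each $N_i$ by the ample divisor $N_i+M$. It is then enough to obtain the error term $dt^2\kappa$, where $\kappa=G\cdot N_2\cdot(M+N_1)^{d-1}>0$.

After scaling, all these divisors are Cartier. By prime avoidance we may also assume that $N_2$ has sections $s,s'$, with $s$ a nonzerodivisor on $G$ and $s'$ a nonzerodivisor on $T=G\cap V(s)$. Take $m$ large with $l=mt$ an integer, and put
$$\Lambda_0=H^0(X,mM)\subseteq\Lambda=H^0(X,mM+lG).$$
Below, $h^i$ denotes length over $\mathcal O$.

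**Step 1: a lower bound.** For $1\leqslant j\leqslant l$, put $F=mM+jN_1$, so that $mM+jG=F-jN_2$. By Serre vanishing, uniformly in $j$, the bundle $F$ has no higher cohomology on $G$ or on $T$. The section $s^j$ then gives
$$(h^0-h^1)(G,F-jN_2)=h^0(G,F)-h^0(jT,F).$$
Using $s'$ we get $h^0(jT,F)\leqslant j\,h^0(T,F)$. By Riemann–Roch, the displayed number is at least
$$\frac{m^d}{d!}\,G\cdot M^d-j\,\frac{m^{d-1}}{(d-1)!}\,\kappa-O(m^{d-1}).$$
The function $h^0-h^1$ is superadditive in short exact sequences, and $H^1(X,mM)=0$. Summing over $j$ gives
$$\mathrm{length}(\Lambda/\Lambda_0)\geqslant\frac{m^{d+1}}{d!}\Big(t\,G\cdot M^d-\tfrac d2t^2\kappa\Big)-O(m^d).$$

**Step 2: an upper bound.** The base ideal $\mathfrak b$ of $mM+lG$ contains $\mathcal O_X(-lG)$. Put $D=tG-\frac1m[\mathfrak b]$. Then $0\leqslant D\leqslant tG$ and $M+D$ is nef. Elements of $\Lambda$, viewed as rational sections of $mM$, have poles bounded by $mD$.

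Let $\Lambda_j=\Lambda\cap\pi^{-j}\Lambda_0$; this equals $\Lambda$ for some $j=O(m)$. Multiplication by $\pi^j$ embeds $\Lambda_j/\Lambda_{j-1}$ in $H^0(X_k,mM)$. The sections in its image are zero at every generic point $\xi$ with $mD(\xi)\leqslant j-1$.

Let $\mu_\xi$ be the contribution of $\xi$ to $\deg M^d$. Apply Riemann–Roch to the finitely many ideals of $\mathcal O_{X_k}$ defined by such vanishing conditions. This gives
$$\mathrm{length}(\Lambda_j/\Lambda_{j-1})\leqslant\frac{m^d}{d!}\sum_{mD(\xi)>j-1}\mu_\xi+O(m^{d-1}).$$
Since $\sum_\xi D(\xi)\mu_\xi=D\cdot M^d$, summing over $j$ yields
$$\mathrm{length}(\Lambda/\Lambda_0)\leqslant\frac{m^{d+1}}{d!}\,D\cdot M^d+O(m^d).$$
Comparing the two bounds for large $m$ proves the lemma. ∎

### 4.3. Test ideals

This subsection is a variant of the theory in [HLS]. We give proofs because we need constants that are uniform in the divisor.

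Write $H^i_\pi$ for the cohomology of $R\Gamma_{(\pi)}R\Gamma$. For a divisor $P$, put
$$\mathcal H^i(P)=\varinjlim_{X''}H^i_\pi(X'',\mathcal O(-P)).$$
Here $X''$ runs over the normal projective alterations of $X$ on which $P$ is Cartier, with function fields inside a fixed algebraic closure. Bigness will refer to the generic fiber.

**Theorem 4.3** (Bhatt; Kawamata–Viehweg). *If $P$ is big and semiample, then $\mathcal H^i(P)=0$ for $i\leqslant d$.*

*Proof.* In residue characteristic $p$, [BMP+, Corollary 3.7] states that $H^i_\pi$ of $\mathcal O(-P)$ vanishes on the absolute integral closure of $X''$ for $i<\dim X''=d+1$. In residue characteristic zero, regular $X''$ are cofinal by [dJ]. For these, $H^i_\pi(X'',\mathcal O(-P))$ is dual to $H^{d+1-i}(X'',\omega_{X''}(P))$, which vanishes for $i\leqslant d$ by [Mu, Theorem A]. ∎

Fix a very ample Cartier divisor $L$ and an embedding $\omega_X\subseteq\mathcal O_X(wL)$ with $w\geqslant0$. By Grothendieck and local duality, the finite $\mathcal O$-module
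$$\Omega_j=H^0(X,\omega_X(jL))\subseteq H^0(X,(j+w)L)$$
is Matlis dual to $H^{d+1}_\pi(X,-jL)$. For a divisor $\Phi\geqslant0$, put
$$\mathbf K_j(\Phi)=\ker\big(H^{d+1}_\pi(X,-jL)\to\mathcal H^{d+1}(jL-\Phi)\big),$$
and let $\mathbf B_j(\Phi)\subseteq\Omega_j$ be its annihilator. The module $\mathbf B_j(\Phi)$ decreases as $\Phi$ increases.

**Lemma 4.4.** *Let $\mathfrak n\neq0$ be an ideal with $\mathfrak n(cL)$ generated by sections $s_1,\dots,s_r$. Then*
$$\sum_i s_i\,\mathbf B_{j-c}(\Phi)\subseteq\mathbf B_j(\Phi+[\mathfrak n]).$$
*Equality holds if $P_i=(j-ic)L-\Phi+(i-1)[\mathfrak n]$ is big and semiample for $1\leqslant i\leqslant r$.*

*Proof.* The $s_i$ generate $cL-[\mathfrak n]$. They give an exact Koszul complex
$$0\to\mathcal O(-P_0)\to\mathcal O(-P_1)^{\oplus r}\to\cdots\to\mathcal O(-P_r)\to0.$$
Its first map shows that $\mathbf K_j(\Phi+[\mathfrak n])\subseteq\bigcap_i s_i^{-1}\mathbf K_{j-c}(\Phi)$. Under the positivity hypothesis, Theorem 4.3 makes $\mathcal H^{d+1}(P_0)\to\mathcal H^{d+1}(P_1)^{\oplus r}$ injective, and the inclusion is an equality. Now take annihilators. ∎

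**Proposition 4.5.** *Suppose that $L$ is generated by $r$ sections. Let $\Phi\geqslant0$, and suppose that $aL-\Phi$ is semiample for an integer $a\geqslant0$. Let $j\geqslant a+r$.*

*(a) The base ideal $\tau(\Phi)\subseteq\mathcal O_X$ of $\mathbf B_j(\Phi)\subseteq H^0(X,(j+w)L)$ is independent of $j$.*

*(b) Suppose that $\Phi(\xi)<b$ for an integer $b$ and a generic point $\xi$ of $X_k$. Then $\mathbf B_j(\Phi)\not\subseteq\pi^b\Omega_j$. In particular, $\tau(\Phi)$ is always nonzero.*

*(c) If $\mathfrak n\ne0$ and some twist $\mathfrak n(cL)$ is generated by $r$ sections, then for $q\geqslant r$,*
$$\mathfrak n^q\,\tau(\Phi)\subseteq\tau(\Phi+q[\mathfrak n])\subseteq\mathfrak n^{q-r}\,\tau(\Phi).$$

*Proof.* Lemma 4.4 for the unit ideal gives $\mathbf B_{j+1}(\Phi)=H^0(X,L)\cdot\mathbf B_j(\Phi)$, which proves (a).

For (c), apply the lemma with $j\gg0$. It gives $\mathfrak n\,\tau(\Phi+(q-1)[\mathfrak n])\subseteq\tau(\Phi+q[\mathfrak n])$ for all $q\geqslant1$, with equality for $q\geqslant r$. Both inclusions follow.

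For (b), the formula for $\mathbf B_{j+1}$ shows that it suffices to treat arbitrarily large $j$. Take $j=(d+1)m$, where $m>a$ and $mL$ has $d+1$ sections without common zero. Their Koszul complex has intermediate terms that are sums of the $\mathcal O(-imL)$ with $1\leqslant i\leqslant d$. It gives connecting maps
$$\partial\colon H^1_\pi(X,\mathcal O_X)\to H^{d+1}_\pi(X,-jL),\qquad\partial'\colon\mathcal H^1(-aL)\to\mathcal H^{d+1}((j-a)L).$$
By Theorem 4.3, $\partial'$ is injective.

Choose a section of a multiple of $aL-\Phi$ not vanishing at $\xi$, and extract a root. This gives a section $z$ of $aL-\Phi$ on an alteration. Since $\Phi(\xi)<b$, the quotient $z/\pi^b$ is not a regular section of $aL$ on any alteration. So its class in $\mathcal H^1(-aL)$ is nonzero.

Put $\eta=\partial(\pi^{-b})$. Then $\pi^b\eta=0$ and $z\eta=\partial'(z/\pi^b)\ne0$. Multiplication by $z$ factors through $\mathcal O(-jL+\Phi)$, so $\eta\notin\mathbf K_j(\Phi)$. Thus some element of $\mathbf B_j(\Phi)$ pairs nontrivially with $\eta$, and that element is not divisible by $\pi^b$. ∎

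## 5. Proofs

### 5.1. An envelope estimate

In §5.1 and §5.2, let $X$ be as in §4. Let $A$ be an ample line bundle on $X_k$, and let $H$ be a nef effective Cartier divisor on $X$ without vertical components. Assume that
$$c_0:=2\deg A^d-\deg(A+H)^d>0.$$

Choose a very ample divisor $L$ on $X$ such that $B=L|_{X_k}-A$ is generated by finitely many sections $b_i$, $i\in I$. Let $\mathfrak j_i\subseteq\mathcal O_X$ be the ideal of the zero scheme of $b_i$ in $X_k$. Define the cutoff divisors
$$\chi_i=1-[\mathfrak j_i].$$
Since $\pi\in\mathfrak j_i$ and $\sum\mathfrak j_i=\mathcal O_X$, we have $0\leqslant\chi_i\leqslant1$ and $\max_i\chi_i=1$.

**Lemma 5.1.** *The class $B+\chi_i$ is nef, and it is trivial on the support of $\chi_i$. Consequently, the divisor $L+\chi_i$ is nef and has the same class as $A$ on that support.*

*Proof.* On a modification $X'$ carrying $\chi_i$, the image of $b_i\colon B^{-1}\to\mathcal O_{X'_k}$ is
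$$\mathcal O(-[\mathfrak j_i])/\pi\mathcal O_{X'}=\mathcal O(-[\mathfrak j_i])|_{\chi_i}.$$
A surjection of line bundles on $\chi_i$ is an isomorphism, which gives the triviality. On any curve not in the support of $\chi_i$, both $B$ and $\chi_i$ have nonnegative degree. ∎

**Proposition 5.2.** *For each $n\geqslant1$ there is a vertical divisor $\varphi_n\leqslant-\min(H,n)$ such that:*

- *$\varphi_n(\xi)>-1$ for some generic point $\xi$ of $X_k$;*
- *$A+\varphi_n$ is ample on the special fiber of an admissible modification carrying $\varphi_n$ and all the $\chi_i$.*

*Proof.* Put $\psi=-\min(H,n)$. It vanishes at the generic points of $X_k$, and $H+\psi$ is nef by Lemma 4.1(a). Let $\mathcal P$ be the set of vertical divisors $\varphi\leqslant\psi$ on admissible modifications such that $A+\varphi$ is nef. It contains $-n$.

We shall use the following perturbation. If an admissible modification $X'$ carries $\varphi\in\mathcal P$, it carries a vertical $\varphi^\circ\leqslant\varphi$ with $A+\varphi^\circ$ ample on $X'_k$: take a small negative multiple of the exceptional divisor and subtract a constant. For rational $0<\delta<1$, the divisor $\varphi_\delta=(1-\delta)\varphi+\delta\varphi^\circ$ satisfies $\varphi_\delta\leqslant\varphi$, and $A+\varphi_\delta$ is ample on $X'_k$.

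It therefore suffices to find $\varphi\in\mathcal P$ with $\varphi(\xi)>-1$ for some $\xi$. Suppose there is none. Define
$$\mathcal E(\varphi)=\sum_{j=0}^d\varphi\cdot(A+\varphi)^jA^{d-j},$$
which is nonpositive on $\mathcal P$. By symmetry of intersection numbers,
$$\mathcal E(\varphi')-\mathcal E(\varphi)=\sum_{j=0}^d(\varphi'-\varphi)\cdot(A+\varphi')^j(A+\varphi)^{d-j}.\tag{1}$$
We shall increase $\mathcal E(\varphi)$ by a positive amount independent of $\varphi\in\mathcal P$, which is absurd.

**Step 1: there is mass below the obstacle.** Put $\theta=\max(\psi,\varphi+1)$, $\rho=\theta-\psi$ and $\omega=A+H$. Then $0\leqslant\rho\leqslant1$. By our assumption, $\rho$ vanishes at the generic points of $X_k$, so $\rho\cdot A^d=0$. The classes $\omega+\varphi$, $\omega+\psi$ and $\omega+\theta$ are nef, and
$$\rho\cdot(A+\varphi)^d\leqslant\rho\cdot(\omega+\varphi)^d=\rho\cdot(\omega+\theta)^d\leqslant\rho\cdot(\omega+\psi)^d.$$
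The equality holds because $\rho$ and $\theta-\varphi-1$ have disjoint supports. The last inequality is Lemma 4.1(b), since the difference of its two sides is $\sum_j\rho\cdot\rho\cdot(\omega+\theta)^j(\omega+\psi)^{d-1-j}$.

Now $\omega+\psi=A+(H+\psi)$, so $(\omega+\psi)^d-A^d$ is a sum of products of nef classes. As $\rho\leqslant1$ and $\rho\cdot A^d=0$, we get $\rho\cdot(\omega+\psi)^d\leqslant\deg\omega^d-\deg A^d$. Since $1-\rho=\min(\psi-\varphi,1)$, it follows that
$$\min(\psi-\varphi,1)\cdot(A+\varphi)^d\geqslant c_0.$$

**Step 2: passing to an algebraic class.** The effective divisors $\min(\psi-\varphi,\chi_i)$ have maximum $\min(\psi-\varphi,1)$. So one of them, say $G=\min(\psi-\varphi,\chi_i)$, satisfies $G\cdot(A+\varphi)^d\geqslant c_0/|I|$. We have $G=N_1-N_2$, where
$$N_1=L+H+\psi+\chi_i,\qquad N_2=L+H+\max(\varphi+\chi_i,\psi).$$
Both are nef, by Lemmas 5.1 and 4.1(a).

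Choose an admissible modification $X'$ carrying all these divisors, and perturb $\varphi$ on it. The divisor $M=L+\chi_i+\varphi_\delta$ has class $(A+\varphi_\delta)+(B+\chi_i)$, so it is ample on $X'$. By Lemma 5.1, its class agrees with $A+\varphi_\delta$ on the support of $\chi_i$. For small $\delta$ we therefore have $G\cdot M^d\geqslant c_0/(2|I|)$. Since $G\leqslant1$, we also have
$$G\cdot(2M+N_1+N_2)^d\leqslant\deg(4L+2H)^d.$$

Apply Lemma 4.2 on $X'$, with $t$ small and depending only on these bounds. We obtain $0\leqslant D\leqslant G$ with $M+D$ nef and $D\cdot M^d\geqslant\epsilon$. Here $\epsilon>0$ is independent of $\varphi$ and $\delta$.

**Step 3: returning to $A$.** Put $\varphi'=\varphi_\delta+D$. Then $\varphi'\leqslant\varphi+G\leqslant\psi$. On a curve in the support of $\chi_i$, the class $A+\varphi'$ has the same degree as $M+D$. Any other curve is not in the support of $D$, so $A+\varphi_\delta$ and $D$ both have nonnegative degree on it. Thus $\varphi'\in\mathcal P$.

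By (1),
$$\mathcal E(\varphi')-\mathcal E(\varphi_\delta)\geqslant D\cdot(A+\varphi_\delta)^d=D\cdot M^d\geqslant\epsilon.$$
Since $\mathcal E(\varphi_\delta)\to\mathcal E(\varphi)$ as $\delta\to0$, we can achieve $\mathcal E(\varphi')\geqslant\mathcal E(\varphi)+\epsilon/2$. ∎

### 5.2. Passing to the limit, and proof of Theorem 2.7

**Proposition 5.3.** *For every rational $\delta>0$ there is a divisor $E\geqslant0$ such that $A-H+\delta L-E$ is nef.*

*Proof.* Put $\mathfrak n_n=\mathcal O_X(-H)+(\pi^n)$, so that $[\mathfrak n_n]=\min(H,n)$. Choose $r$, independent of $n$, such that $L$ and suitable twists of all the $\mathfrak j_i$ and $\mathfrak n_n$ are generated by $r$ sections. Let $w$ be as in §4.3. Fix $q>r$ and put
$$\Phi_n=-q\varphi_n,\qquad j=q+r,\qquad\alpha=(q-r)A+(2r+w)L.$$
The divisors $L+\varphi_n$ and $L+\chi_i+\varphi_n$ are ample on a modification. So Proposition 4.5 applies with $a=q$ to $\Phi_n$ and to $\Phi_n+q[\mathfrak j_i]$.

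**Step 1: the class $\alpha-[\tau(\Phi_n)]$ is nef.** By Proposition 4.5(c),
$$[\tau(\Phi_n+q[\mathfrak j_i])]=[\tau(\Phi_n)]+(q-r)[\mathfrak j_i]+R_i,\qquad0\leqslant R_i\leqslant r[\mathfrak j_i].$$
By Proposition 4.5(a), subtracting this divisor from $(j+w)L$ gives a nef class.

Let $C$ be a curve in the special fiber of a modification carrying these divisors. Choose $i$ such that $C$ is not in the support of $[\mathfrak j_i]$. Then $R_i\cdot C\geqslant0$. Also $C$ lies in the support of $\chi_i$, so $[\mathfrak j_i]\cdot C=B\cdot C$ by Lemma 5.1. Hence
$$\big((j+w)L-(q-r)B-[\tau(\Phi_n)]\big)\cdot C\geqslant0.$$
This is the claim, since $(j+w)L-(q-r)B=\alpha$.

**Step 2: the limit ideal.** Put $\Lambda_n=\sum_{m\geqslant n}\mathbf B_j(\Phi_m)\subseteq\Omega_j$ and $\Lambda=\bigcap_n\Lambda_n$. Let $\mathfrak a_n$ and $\mathfrak a$ be the corresponding base ideals. Since $\mathcal O$ is complete, Chevalley's lemma shows that for each $\nu$,
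$$\Lambda_n\subseteq\Lambda+\pi^\nu\Omega_j\qquad\text{for }n\gg0.\tag{2}$$
We have $\Phi_n(\xi)<q$ for some $\xi$. So $\Lambda_n\not\subseteq\pi^q\Omega_j$ for all $n$, by Proposition 4.5(b). Therefore $\Lambda\neq0$, and $\mathfrak a\ne0$.

Each $\mathfrak a_n$ is a finite sum of ideals $\tau(\Phi_m)$. So $\alpha-[\mathfrak a_n]$ is nef by Step 1 and Lemma 4.1(a). By (2), $\mathfrak a+(\pi^\nu)=\mathfrak a_n+(\pi^\nu)$ for $n\gg0$. As $\alpha$ is nef, Lemma 4.1(a) shows that $\alpha-\min([\mathfrak a],\nu)$ is nef for every $\nu$. By Lemma 4.1(c), $\alpha-[\mathfrak a]$ is nef.

**Step 3: vanishing along $H$.** Since $\Phi_m\geqslant q[\mathfrak n_m]$, Proposition 4.5(c) gives $\tau(\Phi_m)\subseteq\mathfrak n_m^{q-r}$. Thus $\mathfrak a\subseteq\mathcal O_X(-(q-r)H)+(\pi^n)$ for every $n$. All closed points of $X$ lie in $X_k$, so Krull's intersection theorem gives $[\mathfrak a]\geqslant(q-r)H$.

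Put $E=[\mathfrak a]/(q-r)-H\geqslant0$. By Step 2, the class $A-H+\frac{2r+w}{q-r}L-E$ is nef. Now take $q$ large. ∎

*Proof of Theorem 2.7.* Let $A$ and $N$ be as in the theorem, and fix an ample divisor $L_0$. Choose a rational $\delta>0$ with $\deg(A+N+4\delta L_0)^d<2\deg A^d$. Put $A_1=A+\delta L_0$. Choose an effective $H\sim_{\mathbb Q}N+3\delta L_0$ without vertical components.

A common multiple of $A_1$ and $H$ satisfies the assumptions of §5.1, with $L$ a multiple of $L_0$. Proposition 5.3 gives $E\geqslant0$ on a modification $X'$ such that
$$A_1-H+\delta L_0-E=A-N-\delta L_0-E$$
is nef. Since $X'\to X$ is a blowup, there is an effective $\mathbb Q$-Cartier divisor $F$ with $\delta L_0-F$ ample on $X'$. Then $A-N-(E+F)$ is ample on $X'_k$. ∎

### 5.3. Proof of Theorem 2.6

Necessity holds because vertical divisors do not change degrees. The last sentence of the theorem is clear. For sufficiency, let $t_0\geqslant0$ be the infimum of the rational $t\geqslant0$ for which $A+tL$ is Kähler. Adding a nonnegative multiple of $L$ preserves being Kähler. So it suffices to show that $A+tL$ is Kähler for some rational $t<t_0$, as this forces $t_0=0$.

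Let $Z$ be a horizontal subvariety, with normalization $Z^\nu$. Let $\mathfrak a$ be an ideal that is nonzero on $Z$, and let $\lambda>0$ be rational. We say that $(\lambda,\mathfrak a)$ *works on $Z$* if $A+tL-\lambda[\mathfrak a]$ is a nef class over $Z^\nu$ for some rational $t<t_0$.

**Step 1: one subvariety.** *Every nonzero ideal $\mathfrak c\subseteq\mathcal O_Z$ contains an ideal $\mathfrak a$ such that some $(\lambda,\mathfrak a)$ works on $Z$.*

This is trivial if $e=\dim Z_K$ is zero. Otherwise, use the hypothesis at $t_0$ to choose rational $\epsilon>0$ and $t\in(t_0,t_0+\epsilon)$ with
$$\big((A+(t+\epsilon)L)^e\cdot Z_k\big)<2\big((A+tL)^e\cdot Z_k\big).$$
The class $A+tL$ becomes ample after subtracting an effective vertical divisor on a blowup. Apply Theorem 2.7 to the resulting class on the normalized strict transform of $Z$, with $N=\epsilon L$. We obtain a modification $h\colon Z'\to Z^\nu$ and $E\geqslant0$ with $A+(t-\epsilon)L-E$ ample on $Z'_k$.

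Then $-E$ is $h$-ample. So $mE=[\mathfrak a']$ for the ideal $\mathfrak a'=h_*\mathcal O(-mE)$ and a suitable $m$. Using the conductor, choose a nonzero ideal $\mathfrak c'$ of $\mathcal O_{Z^\nu}$ contained in $\mathfrak c$. Choose $a$ with $aL-[\mathfrak c']$ nef. For $n$ so large that $t-\epsilon+a/(mn)<t_0$, the pair $(1/(mn),\ \mathfrak c'\mathfrak a'^n)$ works.

**Step 2: gluing.** *For every reduced closed $W\subseteq X$ flat over $\mathcal O$, some pair $(\mu,\mathfrak b)$ with $\mathfrak b\subseteq\mathcal O_X$ open works on all components of $W$.*

We use Noetherian induction, the empty case being trivial. Let $Z$ be a component of $W$, and let $W_1$ be the union of the others. By Step 1, some $(\lambda,\mathfrak a)$ works on $Z$, with $\mathfrak a\subseteq\mathcal O_X$ zero on $W_1$. Let $W'$ be the reduced closure of $W_K\cap V(\mathfrak a)$. Then $W_1\subseteq W'\subsetneq W$, so some $(\mu,\mathfrak b)$ with $\mathfrak b$ open works on the components of $W'$. Fix a common $t<t_0$, and put $\alpha=A+tL$.

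Let $\widetilde Z$ and $\widetilde W'$ be the strict transforms in the blowup of $\mathfrak b$, and let $\mathcal I$ be the ideal of $\widetilde W'$. On $\widetilde Z$ we have $\pi^c\mathcal I^l\subseteq\mathfrak a\mathcal O_{\widetilde Z}$ for some $c$ and $l$. Take an integer $n\geqslant\lambda c$ and a common denominator $m$ of $\lambda$ and $\mu$. We claim that the pair
$$\big(1/m,\ \mathfrak a^{m\lambda}+\pi^{mn}\mathfrak b^{m\mu}\big)$$
works on all components of $W$. On those of $W_1$, its divisor is $\mu[\mathfrak b]+n$, so it works there. On $Z$, its divisor is $\Psi=\min(\lambda[\mathfrak a],\mu[\mathfrak b]+n)$.

Let $C$ be a curve in the special fiber of a modification of $Z^\nu$ carrying these divisors and dominating $\widetilde Z$. If $C$ is not in the support of $\lambda[\mathfrak a]-\Psi$, then
$$(\alpha-\Psi)\cdot C\geqslant(\alpha-\lambda[\mathfrak a])\cdot C\geqslant0.$$
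If $C$ is in that support, then $\Psi=\mu[\mathfrak b]+n$ near $C$. In this case $C$ maps into $\widetilde W'$. For otherwise $\lambda[\mathfrak a]\leqslant\lambda c\leqslant n$ near the generic point of $C$, and $\Psi=\lambda[\mathfrak a]$ there. Since $\alpha-\mu E_{\mathfrak b}$ is nef on $\widetilde W'_k$, we again get $(\alpha-\Psi)\cdot C\geqslant0$.

**Step 3: conclusion.** Take $W=X_{\rm red}$. Then $A+tL-\mu E_{\mathfrak b}$ is nef on the blowup of $\mathfrak b$, for some $t<t_0$. For a rational $t'\in(t,t_0)$ and a small $\delta>0$, the divisor $(t'-t)L-\delta E_{\mathfrak b}$ is ample. So $A+t'L$ is Kähler. ∎

### 5.4. Proof of Theorem 2.4

If $g$ is a lift, then $\dim f(Z_k)=\dim g(Z)_k=\dim Z_K$. Conversely, assume the dimension condition. It says that the nef line bundle $A=f^*\mathcal O_Y(1)$ has positive top self-intersection on every $Z_k$. By Theorem 2.6, $A-\lambda E_{\mathfrak b}$ is ample on the special fiber of the blowup $h\colon X_1\to X$ of some open ideal $\mathfrak b$.

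Cover $Y$ by finitely many affine opens $V$ on which $\mathcal O_Y(1)$ is trivial. Let $\mathfrak X_V$ be the open formal subscheme of the completion $\widehat X$ lying over $V$.

**Step 1: bounded torsion.** Over $V$, the divisor $-E_{\mathfrak b}$ is ample on $X_{1,k}$. By Serre vanishing and flatness, for $m\gg0$ the sheaf $\mathcal O(-mE_{\mathfrak b})$ has no higher cohomology on the part of $\widehat X_1$ over $V$. Also $Rh_*\mathcal O(-mE_{\mathfrak b})=\mathfrak b^m$ for $m\gg0$. Therefore $H^1(\mathfrak X_V,\mathfrak b^m)=0$. Since $\mathfrak b$ is open, $H^1(\mathfrak X_V,\mathcal O_{\widehat X})$ is killed by some $\pi^c$, and we may take $c$ independent of $V$.

**Step 2: lifting functions.** Put $R_V=\Gamma(\mathfrak X_V,\mathcal O_{\widehat X})$ and $S_V=\Gamma(f^{-1}V,\mathcal O_{X_k})$. The ring $R_V$ is $\pi$-adically complete and flat over $\mathcal O$, and $R_V/\pi\subseteq S_V$.

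Let $q=p^c$ and $s\in S_V$. The $q$-th powers of local lifts of $s$ agree modulo $\pi^{c+1}$, so $s^q$ lifts to a section of $\mathcal O_{\widehat X}/\pi^{c+1}$. The obstruction to lifting $s^q$ to $R_V$ is then divisible by $\pi^c$ in $H^1(\mathfrak X_V,\mathcal O_{\widehat X})$. By Step 1 it vanishes.

Thus $R_V/\pi$ contains all $q$-th powers of the finitely generated $k$-algebra $S_V$. It follows that $R_V$ is topologically of finite type over $\mathcal O$. It also follows that $\mathrm{Spec}\,S_V\to\mathrm{Spec}(R_V/\pi)$ is a finite homeomorphism, and that $\mathfrak X_V\to\mathrm{Spf}\,R_V$ is proper.

**Step 3: the formal contraction.** By [EGA III, 3.4.2], the direct image of the structure sheaf under this proper map is coherent, hence equal to $\mathcal O_{\mathrm{Spf}R_V}$. Let $X_k\to Y_1\to Y$ be the Stein factorization of $f$. The space $|Y_1|$, with the direct image of $\mathcal O_{\widehat X}$, is therefore a flat formal scheme $\mathfrak X'$ of finite type. We obtain a proper map $\mathfrak g\colon\widehat X\to\mathfrak X'$ with $\mathfrak g_*\mathcal O_{\widehat X}=\mathcal O_{\mathfrak X'}$. By Step 2, the map $X_k\to Y^{(q)}$ factors through a finite map $\mathfrak X'_k\to Y^{(q)}$. In particular, $\mathfrak X'$ is separated.

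Consider a fiber of $\mathfrak g^{\rm rig}\colon X_K^{\rm an}\to\mathfrak X'^{\rm rig}$ over a classical point. It is algebraic by GAGA, and $f$ maps its specialization to a point. By the dimension condition it is finite. So the proper map $\mathfrak g^{\rm rig}$ is finite. Since it pushes the structure sheaf forward to the structure sheaf, it is an isomorphism.

**Step 4: algebraization.** The main theorem of [AY] says that $X\mapsto(X_K,\widehat X,j_X)$ is an equivalence from separated algebraic spaces locally of finite type over $\mathcal O$ to separated gluing triples. Such a triple consists of a separated algebraic space over $K$ and a separated formal algebraic space over $\mathcal O$, both locally of finite type, together with an open embedding of the rigid fiber of the second into the analytification of the first.

Apply this to the triple $(X_K,\mathfrak X',(\mathfrak g^{\rm rig})^{-1})$ and the morphism $(\mathrm{id},\mathfrak g)$. We obtain a surjection $g\colon X\to X'$ onto a separated algebraic space, which is therefore proper. Flatness of $X'$ and the equality $g_*\mathcal O_X=\mathcal O_{X'}$ can be checked on the generic fiber and on the completion. So $g$ is a lift of $f$. ∎

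### 5.5. Proof of Theorem 2.2

**Step 1: full faithfulness** (cf. [Lo]). Let $(u,y)\colon\mathfrak s(X)\to\mathfrak s(X')$ be a morphism of triples. Choose a normal projective model $X_1$ dominating $X$ on which $u$ extends to a morphism $X_1\to X'$. On perfect special fibers this extension factors through $y$. So the image of $X_1$ in $X\times X'$ is finite and birational over $X$. By normality, it is the graph of a morphism $X\to X'$.

This is the only extension of $u$, since $X$ is flat and $X'$ is separated. It induces $y$, since $X_{1,k}\to X_k$ is surjective and perfect schemes are reduced.

**Step 2: the essential image.** The dimension condition holds for $\mathfrak s(X)$, by flatness of closures. Conversely, let $(U,Y,\mathrm{sp})$ satisfy it. Represent $\mathrm{sp}$ by a morphism $f\colon X_k\to Y_0$, where $X$ is a normal projective model of $U$ and $Y_0$ is projective with perfection $Y$.

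By Theorem 2.4, $f$ has a lift $g\colon X\to X'$. The model $X'$ is normal because $g_*\mathcal O_X=\mathcal O_{X'}$. Since $\mathrm{sp}$ is connected, the finite map $X'_k\to Y_0^{(q)}$ is surjective with geometrically connected fibers. It is thus a universal homeomorphism, and so an isomorphism on perfections. Hence $X'$ lies in $\mathbf{Mod}$ and $\mathfrak s(X')\simeq(U,Y,\mathrm{sp})$. ∎

## References

[AGLR] J. Anschütz, I. Gleason, J. Lourenço, T. Richarz, *On the $p$-adic theory of local models*, arXiv:2201.01234.

[Ar] M. Artin, *Algebraization of formal moduli II*, Ann. of Math. 91 (1970).

[AY] P. Achinger, A. Youcis, *Beauville–Laszlo gluing of algebraic spaces*, arXiv:2410.20500.

[BFJ] S. Boucksom, C. Favre, M. Jonsson, *Solution to a non-Archimedean Monge–Ampère equation*, J. Amer. Math. Soc. 28 (2015); *Singular semipositive metrics in non-Archimedean geometry*, J. Algebraic Geom. 25 (2016).

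[BGJKM] J. I. Burgos Gil, W. Gubler, P. Jell, K. Künnemann, F. Martin, *Differentiability of non-archimedean volumes and non-archimedean Monge–Ampère equations*, Algebr. Geom. 7 (2020).

[Bh] B. Bhatt, *Cohen–Macaulayness of absolute integral closures*, arXiv:2008.08070.

[BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron models*, Springer, 1990.

[BMP+] B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, *Globally +-regular varieties and the minimal model program for threefolds in mixed characteristic*, Publ. Math. IHÉS 138 (2023).

[CT] P. Cascini, H. Tanaka, *Relative semi-ampleness in positive characteristic*, Proc. Lond. Math. Soc. 121 (2020).

[dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).

[DP] J.-P. Demailly, M. Păun, *Numerical characterization of the Kähler cone of a compact Kähler manifold*, Ann. of Math. 159 (2004).

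[EGA III] A. Grothendieck, *Éléments de géométrie algébrique III*, Publ. Math. IHÉS 11 (1961).

[FGK] Y. Fang, W. Gubler, K. Künnemann, *On the non-archimedean Monge–Ampère equation in mixed characteristic*, Nagoya Math. J. 259 (2025).

[HLS] C. Hacon, A. Lamarche, K. Schwede, *Global generation of test ideals in mixed characteristic and applications*, arXiv:2106.14329.

[Ke] S. Keel, *Basepoint freeness for nef and big line bundles in positive characteristic*, Ann. of Math. 149 (1999).

[Lo] J. Lourenço, *The Riemannian Hebbarkeitssätze for pseudorigid spaces*, arXiv:1711.06903.

[Mu] T. Murayama, *Relative vanishing theorems for $\mathbf Q$-schemes*, arXiv:2101.10397.

[RG] M. Raynaud, L. Gruson, *Critères de platitude et de projectivité*, Invent. Math. 13 (1971).

[SW] P. Scholze, J. Weinstein, *Berkeley lectures on $p$-adic geometry*, Princeton, 2020.

[TY] T. Takamatsu, S. Yoshikawa, *Minimal model program for semi-stable threefolds in mixed characteristic*, J. Algebraic Geom. 32 (2023).

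[Wi] J. Witaszek, *Relative semiampleness in mixed characteristic*, arXiv:2106.06088.

[WN] D. Witt Nyström, *Duality between the pseudoeffective and the movable cone on a projective manifold*, J. Amer. Math. Soc. 32 (2019).

[Yu] T. Y. Yu, *Gromov compactness in non-archimedean analytic geometry*, arXiv:1401.6452.

[Yua] X. Yuan, *Big line bundles over arithmetic varieties*, Invent. Math. 173 (2008).
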